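# The representation type of cyclotomic quiver Hecke algebras of arbitrary symmetrizable type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We decide whether the cyclotomic quiver Hecke algebra $R^\Lambda(\beta)$ has finite, tame or wild representation type, for every symmetrizable Cartan datum, all $\Lambda$ and $\beta$, all parameters and every characteristic. For symmetric Cartan matrices the answer is a list of nine families of labelled graphs. We also prove that every nonzero $R^\Lambda(\beta)$ is indecomposable, as conjectured by Shan, Varagnolo and Vasserot.

## 1. Results

### 1.1. Previous work

Erdmann and Nakano [EN] found the representation type of blocks of Hecke algebras of type $A$. Ariki [A] treated the other classical types, using the algebras $R^\Lambda(\beta)$ of type $A^{(1)}_\ell$ and level two. The problem for general $R^\Lambda(\beta)$ has been studied one Cartan type at a time:

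- Level one cases in types $A^{(1)}_\ell$, $A^{(2)}_{2\ell}$, $D^{(2)}_{\ell+1}$ and $C^{(1)}_\ell$ are in [AIP, AP, CH].
- Ariki, Song and Wang [ASW] settled all levels in type $A^{(1)}_\ell$; see also Li and Qi [LQ].
- Ariki, Hudak, Song and Wang [AHSW] settled all levels in type $C^{(1)}_\ell$.

To my knowledge, no other affine or indefinite type has been completely treated. We solve the problem uniformly in all symmetrizable types. We keep two ideas from these papers: reduction to dominant weights, and propagation of wildness by induction functors. We do not use their classifications.

### 1.2. Structure theorems

Let $k$ be an algebraically closed field. Let $(a_{ij})_{i,j\in I}$ be a symmetrizable generalized Cartan matrix, with $(\alpha_i,\alpha_j)=d_ia_{ij}$. The polynomials $Q_{ij}(u,v)=Q_{ji}(v,u)$, for $i\neq j$, are subject only to the usual conditions: $Q_{ij}$ is homogeneous for $\deg u=2d_i$ and $\deg v=2d_j$, and it contains the monomial $u^{-a_{ij}}$.

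Fix a dominant $\Lambda$. A *weight* always means a weight of $V=V(\Lambda)$. Put
$$\nu_i=\langle h_i,\nu\rangle,\qquad R_\nu=R^\Lambda(\Lambda-\nu),\qquad d(\nu)=(\Lambda,\Lambda)-(\nu,\nu).$$
Call $\nu$ *serial* if $R_\nu$ is Morita equivalent to some $k[t]/(t^N)$. The case $N=1$ is that of the *extremal* weights $\nu\in W\Lambda$.

"Tame" excludes finite type. The representation type of $R_\nu$ is constant on $W$-orbits, so **throughout, $\mu=\Lambda-\beta$ denotes a dominant weight**. Put
$$S=\{i\in I:\mu+\alpha_i\text{ is a weight}\}.$$

**Theorem A.** *For every weight $\nu$, the algebra $R_\nu$ is indecomposable.*

This was conjectured in [SVV]. It was known for blocks of cyclotomic Hecke algebras and in symmetric finite type; see [SVV, HS].

Let $\Pi$ be the path algebra of $1\rightleftarrows2$, with arrows $\sigma\in e_1\Pi e_2$ and $\rho\in e_2\Pi e_1$. Let $y$ be a central variable, and put
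$$\Sigma_a=\Pi[y]/(\sigma\rho-y^ae_1,\ y^2e_2)\quad(a\ge2),\qquad \Omega_\eta=\Pi[y]/(y^2-\sigma\rho-\eta\rho\sigma)\quad(\eta\in k).$$

**Theorem B.**

1. *If $R_\mu$ is not wild, then $R_\nu$ has finite type for every weight $\nu>\mu$.*
2. *If $R_\mu$ has finite type, its basic algebra is $k[t]/(t^N)$, a zigzag algebra of type $ADE$, or the Brauer tree algebra of a line with exceptional vertex at one end.*
3. *If $R_\mu$ is tame, its basic algebra is commutative with two generators, or is a quotient of some $\Sigma_a$ or $\Omega_\eta$, or becomes a quotient of a clannish algebra after its socle is factored out.*

### 1.3. The criterion

Let $C$ be an algebra and $g\in Z(C)[u]$ a monic polynomial. Let $C\langle g,r\rangle$ be obtained by adjoining the central coefficients of a universal monic factorization $g=g'g''$ with $\deg g'=r$. Write formally $g'=\prod_{s=1}^r(u-x_s)$. Thus $C\langle g,1\rangle=C[x]/(g(x))$, and $k\langle u^m,r\rangle=H^*(\mathrm{Gr}(r,m))$.

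Let $\bar Q_{ji}$ be $Q_{ji}$ rescaled to be monic in $u$, and put $\bar Q_{ii}=(u-v)^{-2}$.

**String rings** are defined recursively. At $\Lambda$, take the ring $k$ and the series $g_j=u^{\Lambda_j}$. Suppose that $(C,(g_j))$ is given at $\lambda$, and that $\lambda+\alpha_i$ is not a weight. Then $g_i$ is a monic polynomial of degree $\lambda_i$, by (K4) below. For $1\le r\le\lambda_i$, assign to $\lambda-r\alpha_i$ the ring and series
$$C\langle g_i,r\rangle,\qquad g_j(u)\prod_{s=1}^r\bar Q_{ji}(u,x_s).\tag{1}$$
Every weight receives at least one string ring. Each is an explicitly presented commutative local algebra. A weight is serial exactly when it has multiplicity one and its string ring is generated by one element.

Suppose that $\dim V_\mu\ge2$ and that $\mu+\alpha_i$ is serial for all $i\in S$. By Lemma 3.1, all weights above $\mu$ are then serial. Choose $T\subseteq S$ representing the distinct lines $f_iV_{\mu+\alpha_i}$. Join $i,j\in T$ when $\mu+\alpha_i+\alpha_j$ is a weight. We shall see that $T$ is a tree.

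Given an edge, call its ends $1,2$. Add $\alpha_1,\alpha_2$ to $\mu+\alpha_1+\alpha_2$ for as long as the result is a weight, reaching
$$\lambda=\mu+p\alpha_1+q\alpha_2.$$
Let $C=k[t]/(t^N)$ and $g_1,g_2$ be the data at $\lambda$. Put $a=-a_{12}$ and $b=-a_{21}$. The edge is *admissible* if, for one of the two numberings of its ends, it appears in this table.

| Type | $(p,q)$ | $(a,b)$ | $(\lambda_1,\lambda_2)$ | Further condition |
|---|---|---|---|---|
| E1 | $(1,1)$ | any | both positive | $C[x_1,x_2]/(g_1(x_1),g_2(x_2),Q_{12}(x_1,x_2))=k$ |
| E2 | $(1,1)$ | $a\ge2,\ b=1$ | $(2,1)$ | $N=1$ |
| E3 | $(2,2)$ | $(1,2)$ | $(2,0)$ | $\operatorname{char}k\ne2$ |
| E4 | $(2,1)$ | $(2,1)$ | $(2,0)$ | $N=1$ |
| E5 | $(2,2)$ | $(2,2)$ | $(1,0)$ | $N=1$ |

An edge is *twisted* if it has type E4, or has type E5 with no $uv$ term in $Q_{12}$. Let
$$T_0=\{i\in T:\mu+\alpha_i\text{ is extremal}\}.$$
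For $i\in T_0$, let $\ell_i$ be the number of twisted edges at $i$, plus one if $\mu_i>0$. Define
$$\Phi(\xi)=\sum_{i\in T_0}(2-\ell_i)\xi_i^2-2\sum_{\text{edges }\{i,j\}\subseteq T_0}\xi_i\xi_j .$$

**Theorem C.** *The following three cases determine the representation type of $R_\mu$.*

**(I)** *If $\dim V_\mu=1$, then $R_\mu$ is Morita equivalent to any string ring $D$ at $\mu$. It has finite type if $D$ needs at most one generator. It is tame if $D$ needs exactly two generators and the quadratic parts of its relations are not all multiples of one square. Otherwise it is wild.*

**(II)** *Suppose that $\dim V_\mu\ge2$ and that all $\mu+\alpha_i$, $i\in S$, are serial. Then $R_\mu$ is not wild if and only if:*

- *all edges of $T$ are admissible;*
- *type E2 occurs only if $|T|=2$;*
- *$\Phi$ is positive semidefinite.*

*It has finite type if and only if, in addition, $T=T_0$ and $\Phi$ is positive definite.*

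**(III)** *Suppose that $\dim V_\mu\ge2$ and that some weight $\nu=\mu+\alpha_i$ is not serial. Then $R_\mu$ is tame if all the following hold, and wild otherwise:*

- *$\dim V_\mu=\dim V_\nu=2$, $\mu_i=0$, and $\nu+\alpha_i$ is not a weight;*
- *$R_\nu$ has finite type, and so is a Brauer tree algebra of some exceptional multiplicity $c\ge1$;*
- *$d(\nu)=4cd_i$, and $g_i(0)\ne0$ in some string ring at $\nu$.*

In (III), finiteness of $R_\nu$ is decided by (II) at the dominant conjugate $\nu^+$ of $\nu$. There $c=1+\max_{j\in T}\nu_j^+$.

**Example.** In type $D_4^{(3)}$, let $\Lambda$ be the basic weight and $\beta=2\delta$. Then $T=\{0,1\}$ and $T_0=\{0\}$. The edge has type E1, with $N=a=b=1$ and $(\lambda_0,\lambda_1)=(2,1)$. So $R^\Lambda(2\delta)$ is tame. By Theorem B, $R^\Lambda(n\delta)$ has finite type for $n\le1$ and is wild for $n\ge3$.

### 1.4. The list in symmetric type

Let $\mathcal G$ be the Dynkin graph on $\operatorname{supp}\beta$, with an extra vertex $\infty$ joined to each $v$ with $\Lambda_v>0$. This is Crawley-Boevey's framing device. Label $v$ by its coefficient $\beta_v$ in $\beta$, and label $\infty$ by $1$.

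Suppose the Cartan matrix is symmetric. Give the edges the multiplicities $-a_{vw}$ and $\Lambda_v$. An edge of multiplicity $m$ at $\infty$ carries the polynomial $Q=(u-v)^m$.

If $\sum_v\Lambda_v\beta_v=1$, delete $\infty$ and rename its neighbour $\infty$. By (K4), this does not change the algebra. For $\beta\neq0$ we may therefore assume $\sum_v\Lambda_v\beta_v\ge2$.

**Theorem D.** *Under these assumptions, $R_\mu$ has finite type exactly when $\mathcal G$ is one of the following:*

- **(F1)** *$1\overset{m}{-}1$, with $m\ge2$;*
- **(F2)** *a simply laced affine Dynkin diagram, labelled by its null root.*

*It is tame exactly in the following cases. Edges are simple unless stated otherwise.*

1. *A cycle with at least three vertices, all labelled $1$, and exactly one multiple edge.*
2. *A cycle with at least three vertices, joined to $\infty$ by a path whose edge at $\infty$ is multiple. All labels are $1$, and the linear forms $Q_{vw}(x_v,x_w)$ on the cycle are linearly independent.*
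3. *A path with at least three vertices, all labelled $1$, whose end edges have multiplicities $m\ge2$ and $2$. Either $m=2$, or $\infty$ is the leaf on the first edge and the polynomial of the last edge is not a square.*
4. *$1\overset{4}{-}2$, with $\operatorname{char}k\ne2$.*
5. *$1\overset{3}{-}2-1$, where $(Q(u,v)-Q(0,v))/u$ is not a square. Here $Q$ belongs to the triple edge and $u$ to the middle vertex.*
6. *A path of one or more vertices labelled $2$, with a vertex labelled $1$ attached at one end by a double edge, and two vertices labelled $1$ attached at the other end. The polynomial of the double edge has a nonzero $uv$ term.*
7. *$1-2\overset{2}{-}2$.*

*Unless specified, $\infty$ may be any vertex labelled $1$.*

## 2. Tools

### 2.1. Quiver Hecke algebras

We use the following known results.

**(K1)** [KK, Ka] Restriction and induction give exact biadjoint functors $E_i,F_i$. They make the projective $R_\nu$-modules categorify $V_\nu$. We have $E_iF_j\cong F_jE_i$ for $i\ne j$, compatibly with dots. If $\nu_i\ge0$, then $E_iF_i\cong F_iE_i\oplus\mathrm{id}^{\oplus\nu_i}$, where the last summands are given by powers of the new dot.

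**(K2)** [SVV, CR, R1] The algebra $R_\nu$ is symmetric, with trace form supported in degree $d(\nu)$. It has a duality fixing every simple module. It is derived equivalent to $R_{w\nu}$ for $w\in W$, and so has the same representation type [Rk, Kr]. Also $d(\nu)\geq0$, with equality exactly for extremal $\nu$ [Kac, §11.4], and
$$d(\nu-\alpha_i)=d(\nu)+2d_i(\nu_i-1).$$

**(K3)** [CR, §5] Let $L$ be simple. Then $F_iL$ is zero or has simple head. If $E_i^2L=0$, then $E_iL$ is zero or simple.

**(K4)** [R1, R2, W, SVV] The series $g_j(u)$ given by
$$g_j(u)e(\mathbf i)=u^{\Lambda_j}\prod_s\bar Q_{j,i_s}(u,x_s)e(\mathbf i)$$
has central coefficients. Let $P$ be a projective $R_\lambda$-module with $E_jP=0$ for all $j\in J\subseteq I$, and put $C=\operatorname{End}P$. For $j\in J$, the series $g_j$ acts on $P$ as a monic polynomial of degree $\lambda_j$. For $\gamma$ supported on $J$,
$$\operatorname{End}\Big(\bigoplus_{\mathbf j\in J^\gamma}F_{\mathbf j}P\Big)\cong (C\otimes R(\gamma))\big/\big(g_{j_1}(x_1)e(\mathbf j)\big),$$
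where $R(\gamma)$ is the quiver Hecke algebra. In particular, $\operatorname{End}(F_j^{(r)}P)=C\langle g_j,r\rangle$.

Thus each string ring is the endomorphism ring of an indecomposable projective, which we call a *string projective*.

### 2.2. Representation type

Order the types as finite $<$ tame $<$ wild.

**(T1)** Passing to a quotient or to an idempotent subalgebra does not increase the type. If the identity of $A$-mod is a summand of a composite of exact functors through $B$-mod, then the type of $A$ is at most that of $B$ [EN, A].

**(T2)** Suppose the quiver of an algebra has a symmetric adjacency matrix, with loops counted on the diagonal. By (K2), this holds for all idempotent subalgebras of $R_\nu$. By the separated quiver criterion, the quotient by the square of the radical is finite, tame or wild according as the spectral radius is $<2$, $=2$ or $>2$.

**(T3)** The type of a commutative local algebra is given by the rule in Theorem C(I) (Drozd, Ringel; see [Ri]). Together with (K4), **this proves Theorem C(I)**.

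**(T4)** Finite-dimensional quotients of special biserial or clannish algebras are not wild [CB]. An algebra with a non-wild degeneration is not wild [G]. An algebra is wild if a $\mathbb Z^n$-covering has a finite convex subcategory whose Tits form is negative on a positive vector [DS, P]. Brauer tree algebras with a given number of edges and multiplicity form a derived equivalence class [GR, Rk].

**(T5)** Let $B$ be symmetric, with idempotents $e,e'$. Suppose $D=eBe$ is commutative, and let $\mathfrak a=\operatorname{ann}_D(eBe')$. Then $\mathfrak a$ is the orthogonal of $eBe'Be$ for the trace form. Hence
$$eBe'Be=\operatorname{ann}_D\mathfrak a,\qquad \dim eBe'Be=\dim D/\mathfrak a.$$

**Lemma 2.1.** *Grade $\Pi[y]$ by giving $\sigma,\rho,y$ degree one.*

(a) *Let $W_1=\Pi[y]/(\sigma\rho,\rho\sigma)$ and $W_2=\Pi[y]/(y^2)$, both taken modulo degrees $\ge3$. They are wild. So is every finite-dimensional graded quotient of $\Pi[y]$ whose degree two part has dimension at least $5$.*

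(b) *Finite-dimensional quotients of $\Sigma_a$ and $\Omega_\eta$ are not wild.*

*Proof.* (a) Both $W_1$ and $W_2$ are covered by the commutative grid $\mathbb Z^2$ in which paths of length three vanish, as do two consecutive steps in one fixed direction. Take that direction to be the second coordinate. Put

- $8$ at $(0,0)$ and $(1,1)$;
- $12,9,6,3$ at $(1,0),(2,0),(2,-1),(3,-1)$;
- $12,9,6,3$ at $(0,1),(-1,1),(-1,2),(-2,2)$.

The only relation on these points is one commutative square. The Tits form is $668-744+64<0$.

For the last assertion, take three consecutive layers of the $\mathbb Z$-covering, with dimensions $(1,1),(2,2),(1,1)$. There are at most three relations among the eight paths of length two. The Tits form is at most $12-16+3<0$.

(b) Filter $\Sigma_a$ by giving $ye_1,ye_2,\sigma,\rho$ the degrees $2,1,a+1,a+1$. In the associated graded algebra,
$$\sigma\rho=(ye_1)\sigma=\rho(ye_1)=(ye_2)^2=0.$$
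So this degeneration is special biserial, and $\Sigma_a$ is not wild.

We have $\Omega_0=\Sigma_2$. The algebra $\Omega_1$ is generated by the idempotent $e_1$ and the square-zero element $ye_1+\sigma-\rho-ye_2$. It is therefore a quotient of a clannish algebra. For $\eta\ne0,1$, the algebra $\Omega_\eta$ belongs to the tame tubular family $A_2(\cdot)$ of [BS]. ∎

## 3. Legal words and indecomposability

*Firing $i$* at a weight $\nu$ means passing to $\nu-\alpha_i$. The *size* of this step is $\nu_i$. The step is *legal* if its size is at least $1$, and is a *jump* if its size is at least $2$. A *legal word* is a sequence of legal steps. Compare the piecewise dominant sequences of [HS].

A legal step leads to a weight. By (K1) and (T1), it decreases neither the weight multiplicity nor the representation type. A step ending at $\mu$ is always a jump.

**Lemma 3.1.** *There is a legal word from every weight $\nu\ge\mu$ to $\mu$. Hence, if $\nu>\mu$, the multiplicity and type at $\nu$ are at most those at some $\mu+\alpha_i$ with $i\in S$.*

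*Proof.* Let $\gamma=\nu-\mu\ne0$. It suffices to find $j\in\operatorname{supp}\gamma$ with $\nu_j\ge1$. Suppose there is none, and let $J$ be a connected component of $\operatorname{supp}\gamma$. Then $\langle h_j,\gamma\rangle\le0$ for $j\in J$, so $J$ is not of finite type.

Write $\Lambda-\nu=\beta'+\beta''$, with $\beta'$ supported on $J$ and $\beta''$ off $J$. For $j\in J$,
$$\langle h_j,\beta'\rangle=\Lambda_j-\langle h_j,\beta''\rangle-\nu_j$$
is a sum of three nonnegative terms. By [Kac, Theorem 4.3], all these sums vanish. So $J$ is a component of $\operatorname{supp}\beta$ on which $\Lambda$ vanishes. This is impossible, because $\mu$ is a weight. ∎

**Lemma 3.2.** *If $R_\nu$ is indecomposable and $\nu_i\ge1$, then $\operatorname{End}(F_iR_\nu)$ is indecomposable.*

*Proof.* A central idempotent commutes with the right action of $R_\nu$. It therefore splits the functor as $F_i=F'\oplus F''$, with both summands exact. By (K1) and (K3), each simple module is killed by exactly one of $F',F''$.

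Consider an extension between a simple module killed by $F'$ and one killed by $F''$. It splits after applying $F_i$, hence after applying $E_iF_i$. Since the identity is a summand of $E_iF_i$, the extension itself splits. As $R_\nu$ is indecomposable, one of $F',F''$ kills all simple modules, and so is zero. ∎

**Proof of Theorem A.** Induct on the height of $\Lambda-\nu$. By (K2), we may assume that $\nu=\mu\neq\Lambda$ is dominant. For $i\in S$, Lemma 3.2 puts $F_iR_{\mu+\alpha_i}$ in a single block $\mathcal B_i$. These modules have direct sum $R_\mu$, so it suffices to show that the $\mathcal B_i$ coincide.

Let $i\ne j$ lie in $S$, and suppose that $\lambda=\mu+\alpha_i+\alpha_j$ is a weight with $\lambda_j\ge1$. Then
$$\operatorname{Hom}(F_jF_iR_\lambda,F_iF_jR_\lambda)\cong\operatorname{Hom}(F_iR_\lambda,F_iE_jF_jR_\lambda)\supseteq\operatorname{End}(F_iR_\lambda).$$
The last space is nonzero because $\lambda$ and $\lambda-\alpha_i$ are weights. So $\mathcal B_i=\mathcal B_j$ in this situation.

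Now let $\mathbf w$ be a legal word from $\kappa$ to $\mu$, and let $\kappa-\alpha_i>\mu$ be a weight. Delete the first occurrence of $i$ in $\mathbf w$. The result is legal from $\kappa-\alpha_i$, since subtracting $\alpha_i$ does not decrease any other coordinate. The last letter changes only if $\mathbf w$ ends in $j,i$ and this last $i$ was deleted. In that case the preceding paragraph gives $\mathcal B_i=\mathcal B_j$. So deletion preserves the block attached to the last letter.

Fix a legal word from $\Lambda$ to $\mu$. Given $l\in S$, choose a chain of weights descending by simple roots from $\Lambda$ to $\mu+\alpha_l$. Successive deletions along this chain reduce the fixed word to the single letter $l$. Hence $\mathcal B_l$ does not depend on $l$. ∎

## 4. The effect of a jump

In this section, $g$ is a monic homogeneous polynomial of degree $m\geq2$ with central coefficients, in a variable of positive degree. For a uniserial graded local algebra, $t$ denotes a suitable homogeneous generator of the radical. If the algebra is $k$, then $t=0$.

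**Lemma 4.1.** *Let $C$ be a finite-dimensional graded local algebra, and let $1\le r\le m/2$. Suppose that $D=C\langle g,r\rangle$ is not wild. Then $C=k[t]/(t^N)$, and either $r=1$ or*
$$(r,m)=(2,4),\qquad\operatorname{char}k\ne2,\qquad g=u^4-t.$$
*Moreover, $D$ is uniserial exactly when $r=1$ and $g=u^m-t$.*

*Proof.* The algebra $D$ maps onto
$$H^*(\mathrm{Gr}(r,m))=k[c_1,\dots,c_r]/(h_{m-r+1},\dots,h_m),$$
where the $h_n$ are the complete symmetric functions. For $r\ge3$ this needs at least three generators. For $r=2$, with $m\ge5$ or characteristic $2$, all quadratic parts of relations are multiples of $c_2^2$. These cases are wild by (T3).

Let $r=1$. If $C$ is not uniserial, replace it by a quotient $k[s,t]/(s,t)^2$. For $D$ to have at most two generators we need $g(0)\ne0$, say $g(0)=t$. Then $t\in\operatorname{rad}^2D$, and the remaining relations have quadratic parts in $ks^2$. So $D$ is wild. If $C$ is uniserial, then $D$ is uniserial exactly when $g(0)$ generates $\operatorname{rad}C$. The intermediate coefficients of $g$ then vanish by degree.

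Let $r=2$ and $g=u^4+z_1u^3+\dots+z_4$. First work modulo $\operatorname{rad}^2C$. The two relations defining $D$ over $C[c_1,c_2]$ have linear parts $z_3,z_4$, so these must span $\operatorname{rad}C$. By degree, $z_1=z_2=0$, and the relations are
$$z_3=c_1(c_1^2-2c_2),\qquad z_4=c_2(c_1^2-c_2).$$
If $z_3\ne0$, then $D$ is $k[c_1,c_2]$ modulo $(z_3,z_4)^2$ and possibly $z_4$. This is wild. Thus $z_4$ generates the radical of the original $C$, and $z_1=z_2=z_3=0$ by degree. ∎

In the case $(r,m)=(2,4)$, putting $s=c_1$ and $v=c_1^2-2c_2$ gives
$$D=k[s,v]/(sv,\ s^{4N}\pm v^{2N}),\qquad\dim D=6N.\tag{2}$$

**Lemma 4.2.** *Let $A$ be the basic algebra of some $R_\nu$ with at least two simple modules. Put $z=g(0)$ and $\Gamma=A[y]/(g(y))$. Then $\Gamma$ is wild unless*

$(*)$ *$m=2$, $A$ is a Brauer tree algebra with two edges and multiplicity $c\ge1$, $z\neq0$, and $\deg z=d(\nu)/c$.*

*If $(*)$ holds, then $\Gamma$ is tame and is a quotient of some $\Sigma_a$ or $\Omega_\eta$.*

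*Proof.* The quiver of $\Gamma$ is obtained from that of $A$ by adding a loop $y$ at each vertex, and removing a loop wherever $z$ represents one. The quiver of $A$ is connected by Theorem A. So $\Gamma$ has infinite type by (T2).

Suppose $\Gamma$ is not wild. By (T2), $A$ has two vertices and one arrow each way, say $\sigma,\rho$. Any loop of $A$ is represented by $z$. If $m\ge3$, killing the loops of $A$ exhibits $W_1$ as a quotient. So $g=u^2+z_1u+z$. There are three cases.

*Two loops.* Sending $z$ to $-y^2$ maps $A/\operatorname{rad}^2A$ into $W_1$. This extends to a surjection $\Gamma\to W_1$, a contradiction.

*One loop, $t=ze_1$.* By Lemma 4.1, $e_1Ae_1$ is uniserial, so $\sigma\rho\in(t^2)$. Since $z$ is central, the radical of $e_2Ae_2$ is generated by $\rho\sigma$. Hence
$$t\sigma=\sigma z\in A\sigma\rho\sigma\subseteq At^2\sigma.$$
Thus $t\sigma=0$, and likewise $\rho t=0$. As $A$ is symmetric, it is the Brauer tree algebra with exceptional end vertex. We may take $\sigma\rho=t^c$, with $c\ge2$. By degree, $z_1=0=ze_2$. So $(*)$ holds, and $\Gamma$ is a quotient of $\Sigma_{2c}$.

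*No loop.* Now $A$ is a symmetric Nakayama algebra, that is, the Brauer tree algebra with exceptional middle vertex. If $z\in\operatorname{rad}^3A$, then $W_2$ is a quotient of $\Gamma$. Otherwise $z$ is a nonzero combination of $\sigma\rho$ and $\rho\sigma$, and $z_1=0$ by degree. So $(*)$ holds, and $\Gamma$ is a quotient of some $\Omega_\eta$.

Conversely, $(*)$ gives one of the last two presentations. Lemma 2.1(b) then applies. ∎

**Proposition 4.3.** *Suppose that $\nu_i\ge2$ and $R_{\nu-\alpha_i}$ is not wild. Then one of the following holds:*

- *$\nu$ is serial;*
- *$\nu+\alpha_i$ is not a weight, and $R_\nu$ and $g_i$ satisfy $(*)$.*

*If $R_{\nu-\alpha_i}$ has finite type, then $\nu$ is serial, $\nu+\alpha_i$ is not a weight, and $g_i=u^{\nu_i}-t$.*

*Proof.* Let $\lambda=\nu+(r-1)\alpha_i$ be the top weight of the $\alpha_i$-string. By (K4), $R_\lambda\langle g_i,r\rangle$ is Morita equivalent to an idempotent subalgebra of $R_{\nu-\alpha_i}$. If $r=1$, apply Lemmas 4.1 and 4.2.

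Let $r\ge2$, so that $\lambda_i\geq2r$. This subalgebra has at least two loops at each vertex, so it has infinite type. The arrows of $R_\lambda$ between distinct vertices survive in it. By (T2) and Theorem A, $R_\lambda$ has a single indecomposable projective $P$. By Lemma 4.1, we have $r=2$ and $\nu_i=2$, and $P_1=F_i^{(2)}P$ has the endomorphism ring $D$ of (2).

If $\dim V_\nu=1$, then $\nu$ is serial, since $\operatorname{End}(F_iP)=k[x]/(x^{4N})$. We assume $\dim V_\nu\ge2$ and derive a contradiction.

By Lemma 3.2, $F_iR_\nu$ has an indecomposable summand $P_2\not\cong P_1$ with $\operatorname{Hom}(P_1,P_2)\ne0$. It is a summand of $F_iP'$, where $P'\not\cong F_iP$ is indecomposable. The head $L$ of $P'$ satisfies $E_iL=0$. By (K3), $F_iP'$ is the sum of $P_2$ and copies of $P_1$. The $\mathfrak{sl}_2$ relations give $E_i^{(2)}F_iP'\cong(E_iP')^{\oplus3}$, and $E_iP'$ is a sum of copies of $P$. Since $\dim D=6N$, we obtain
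$$3N\mid\dim\operatorname{Hom}(P_1,P_2).\tag{3}$$

Put $\Gamma=\operatorname{End}(P_1\oplus P_2)$. Let $y$ be the central element given by the sum of all dots of colour $i$. It acts on $P_1$ as $\pm s$. It acts nontrivially on the two-dimensional $\Gamma$-module
$$\operatorname{Hom}(P_1\oplus P_2,F_iL)=\operatorname{Hom}(P',E_iF_iL),$$
which is supported at vertex $2$. So $ye_2$ is a loop. By (T2), it is the only loop at $2$, there is one arrow each way, and there is at most one loop at $1$.

Choose the arrows $\sigma,\rho$ homogeneous, and put $w=\sigma\rho$. Since $y$ is central, $e_1\Gamma e_2=D\sigma$ and $e_1\Gamma e_2\Gamma e_1=Dw$. The ring $D/Dw$ has at most one generator. So, up to a scalar, $w$ is $s$, or $v$, or $v+\eta s^2$ with $\eta\ne0$. By (T5), $\dim D\sigma=\dim Dw$, which is respectively $4N$, $2N$ or $6N-3$. By (3), only the last case is possible.

Thus $\Gamma$ is generated by the idempotents and $y,\sigma,\rho$. After a grading shift, these three elements have equal degree. The elements $s^2,w$ are independent, and $\sigma y^2\rho=s^2w\ne0$. So $\Gamma$ is a graded quotient of $\Pi[y]$ whose degree two part has dimension at least $5$. This contradicts Lemma 2.1(a). ∎

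Proposition 4.3 and Lemma 3.1 prove **Theorem B(1)**.

## 5. Proof of Theorem C(II)

In this section, all weights above $\mu$ are serial.

### 5.1. The tree

For a connected set $X$ of vertices of $\mathcal G$ containing $\infty$, put
$$\kappa_X=\Lambda-\sum_{v\in X\setminus\{\infty\}}\alpha_v.$$
Firing outward from $\infty$ shows that $\kappa_X$ is a weight. Clearly $\kappa_X\ge\mu$.

**Lemma 5.1.** *Ignoring edge multiplicities, either $\mathcal G$ is a tree, or all its labels are $1$ and it is a cycle joined to $\infty$ by a path of length $\ge0$. In both cases $S$ spans a forest.*

*Proof.* Suppose there is a cycle. A minimal connected set $X$ containing $\infty$ and a cycle spans a cycle with an attached path. Choose adjacent $i,j$ on the cycle, both different from the attaching vertex.

The weight $\kappa_{X\setminus\{i,j\}}$ is highest for $i$ and $j$, and both its $i$- and $j$-coordinates are positive. So $\kappa_X$ has multiplicity at least two, and must equal $\mu$. The attaching vertex is $\infty$ or disconnects $\mathcal G$, so it is not in $S$. ∎

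Now assume $\dim V_\mu\geq2$. For $i\in S$, let $P_i$ be the string projective obtained from the top of the $\alpha_i$-string through $\mu$. Since $\dim V_{\mu+\alpha_i}=1$, the module $F_iR_{\mu+\alpha_i}$ is a sum of copies of $P_i$. Hence the $P_i$, for $i\in T$, are exactly the indecomposable projectives.

For $i\ne j$ we have
$$\operatorname{Hom}(F_iR_{\mu+\alpha_i},F_jR_{\mu+\alpha_j})\cong\operatorname{Hom}(E_jR_{\mu+\alpha_i},E_iR_{\mu+\alpha_j}).$$
All weights above $\mu$ have multiplicity one, so this is nonzero exactly when $\mu+\alpha_i+\alpha_j$ is a weight. By Theorem A, $T$ is connected.

For an edge $\{1,2\}$, the classes of $P_1,P_2$ lie in the irreducible module $U$ generated by $V_\lambda$ under the rank two subalgebra. So $\dim U_\mu\ge2$, which forces $a,b\ge1$. By Lemma 5.1, $T$ is a tree.

Let $B$ be the basic algebra of $R_\mu$. Put $D_i=e_iBe_i=\operatorname{End}P_i$.

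### 5.2. If $B$ is not wild, every edge is admissible

Let $P$ be the indecomposable projective at $\lambda$. We apply (K4) starting from $P$. We rescale dots to normalize $Q=Q_{12}$, and ignore nonzero overall factors.

**First suppose $\lambda_1,\lambda_2\ge1$.** Then $\lambda-\alpha_1-\alpha_2$ has multiplicity at least two, so it equals $\mu$. Writing $C[x_2]/(g_2)=k[s]/(s^{N\lambda_2})$, we get
$$D_1=k[s,x_1]/(s^{N\lambda_2},\ g_1Q).\tag{4}$$

Suppose the condition in E1 fails. If $N\lambda_2\ge2$, the linear parts of $g_1$ and $Q$ in $s,x_1$ are dependent. By (T3), we must then have $N\lambda_2=2$ and $\lambda_1=a=1$. Symmetrically, $N\lambda_1\ge2$ forces $N\lambda_1=2$ and $\lambda_2=b=1$.

For $N=1$, this leaves E2. For $N\ge2$, it leaves $N=2$ and $\lambda_1=\lambda_2=a=b=1$, with $Q=u-v$ and $g_1=g_2$. Shift the dots by the common root of $g_1,g_2$. This identifies $\operatorname{End}(P_1\oplus P_2)$ with the tensor product of $k[t]/(t^2)$ and the zigzag algebra of type $A_2$. That algebra has the wild quotient $W_2$.

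**Now suppose $(\lambda_1,\lambda_2)=(m,0)$.** Write $[p',q']$ for a ring obtained by rule (1), applied inside $U$, at the weight $\lambda-p'\alpha_1-q'\alpha_2$. If $p'\le p$ and $q'\le q$, this ring is not wild. It is uniserial unless $(p',q')=(p,q)$.

In $U$, weights with $p'=1$ have multiplicity at most one. The same holds for $q'=1$ when $m=1$ or $a=1$. So $p\ge2$, and $q\ge2$ unless $m,a\ge2$. If $a=b=1$, then $U$ is multiplicity free. Five cases remain.

1. *$a,b\ge2$.* The ring $[1,1]=C[x,y]/(g_1(x),Q(x,y))$ is uniserial, so $N=m=1$. Next,
$$[2,1]=k[y,x']\big/\big(y^b,\ (Q(x',y)-Q(0,y))/x'\big)$$
is uniserial. Thus $Q$ contains $u^2$ or $uv$, and homogeneity gives $a=2$. Then $[2,2]$ is $k[y,y']$ modulo $y^b$ and a form of degree $2b-2$. It is never uniserial, and it is wild if $b>2$. This gives E5.

2. *$a\ge2$, $b=1$, $m\ge2$.* Since $[1,0]$ is uniserial, $g_1=u^m-t$. Then
$$[2,1]=k[x,x']\Big/\Big(x^{mN},\ \frac{x'^m-x^m}{x'-x}\cdot\frac{x'^a-x^a}{x'-x}\Big).$$
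This is not uniserial. It is wild unless $m=a=2$ and $N=1$. This gives E4.

3. *$a\ge2$, $b=m=1$.* Dominance gives $p\ge2q\geq4$ and $aq\ge2p-1$, so $a\ge4$. Let $x$ be the root of $g_1$. The ring $[2,1]=C[x']/((x'^a-x^a)/(x'-x))$ is uniserial, so $N=1$. The ring $[3,1]=k\langle u^{a-1},2\rangle$ is uniserial, so $a=4$. Then $[3,2]=[3,1]=k[s]/(s^3)$. Finally, $[4,2]$ is defined by two cubic forms in two variables. It is wild, a contradiction.

4. *$a=1$, $b\ge2$, $m\ge2$.* Here
$$[2,2]=[2,0]\big\langle(u^b-x_1)(u^b-x_2),2\big\rangle$$
is not uniserial. Lemma 4.1 forces $b=2$, $\operatorname{char}k\ne2$, and $x_1+x_2=0$ in $[2,0]$. The last condition forces $m=2$. This gives E3.

5. *$a=m=1$, $b\ge2$.* Dominance gives $q\ge2p-1\ge3$ and $bp\ge2q$, so $b\ge3$. Let $x$ be the root of $g_1$. The ring $[1,2]=C\langle u^b-x,2\rangle$ is uniserial. So $b=3$ and $[1,2]=k[s]/(s^{3N})$, where $s^3=x$ and $u-s$ is the remaining factor of $u^3-x$. Firing $1$ adjoins another root equal to $x$. The series $g_2$ then becomes $(u-s)^2$. So $[2,3]=k[s,y]/(s^{3N},(y-s)^2)$ is wild, a contradiction.

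### 5.3. The structure of admissible edges

Call an edge $\{i,j\}$ *Brauer of multiplicity $r$* if there are $\sigma\in e_iBe_j$ and $\rho\in e_jBe_i$ such that the elements $(\sigma\rho)^n\sigma$ and $\rho(\sigma\rho)^n$, for $0\le n<r$, are bases of these two spaces. Call it *light* if $r=1$ and *heavy* if $r\geq2$. By (T5), $(\sigma\rho)^r$ spans the socle of $D_i$.

**Types E1 and E2.** By (K4), each off-diagonal space is generated by a crossing over
$$M=C[x_1,x_2]/(g_1,g_2).$$
By adjunction it has dimension $N\lambda_1\lambda_2$, so it is free of rank one. The double crossing is $Q$.

In type E1, $Q$ generates the maximal ideal of $M$. So the edge is Brauer of multiplicity $N\lambda_1\lambda_2$. In type E2, $\operatorname{End}(P_1\oplus P_2)=\Sigma_a$.

**Types E3, E4 and E5.** Take respectively
$$(j,i,r,P')=(1,2,2,P),\quad(1,2,1,P),\quad(2,1,1,F_1P).$$
Call $j$ the *special end*. Then $P_j=F_jF_i^{(r)}F_jP'$ and $P_i=F_i^{(r)}F_j^{(2)}P'$. Let $x,x'$ be the two dots of colour $j$. Rule (1) gives
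$$D_j=k[x,x']/\big(x^{2N},\ (x'+x)(x'+\gamma x)\big).\tag{5}$$
Here $\gamma=-1,\ 1,\ 1-\tau^2$ respectively, where $Q=u^2+\tau uv+v^2$ in type E5.

Since $E_i^{(r)}F_i^{(r)}F_jP'\cong F_jP'$, adjunction gives isomorphisms of $D_j$-modules
$$\operatorname{Hom}(P_i,P_j)\cong\operatorname{Hom}(F_j^{(2)}P',F_j^2P')\cong D_j/(x'+x).$$
The opposite Hom space is dual to this one, hence isomorphic to it. Choose homogeneous generators $\sigma\in e_jBe_i$ and $\rho\in e_iBe_j$. By (T5), $w=\sigma\rho$ generates the ideal $(x'+\gamma x)$. If $\gamma\ne1$, the edge is therefore Brauer of multiplicity $2N$.

The case $\gamma=1$ is exactly the twisted case. Here $N=1$, $i\in T_0$, and $w\sigma=0$. The element $\rho\sigma$ has square zero and degree $d(\mu)/2$ in the uniserial ring $D_i$. So it vanishes, and $e_iBe_jBe_i=k\rho x\sigma$. By (T5),
$$x^2=0,\qquad\rho\sigma=0,\qquad\sigma\operatorname{rad}D_i=0=(\operatorname{rad}D_i)\rho.\tag{6}$$

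Finally, note that an admissible edge is light exactly when both its ends lie in $T_0$.

### 5.4. Gluing

Assume that all edges are admissible. Since $T$ is a tree, every path $i\to j\to l$ through three distinct vertices is zero.

Suppose an edge has type E2. At either end, every cycle through another vertex annihilates $M\cong k[y]/(y^2)$. So both ends carry loops. If $|T|>2$, then $B$ is wild by (T2). If $|T|=2$, then $B=\Sigma_a$ is tame, and $\Phi\geq0$. From now on, assume that E2 does not occur.

**The special end $j$ of a twisted edge is a leaf.** A second edge at $j$ cannot be light. If it were heavy, its cycle would lie in $\operatorname{ann}(\sigma)=Dw$, where $D=D_j$, and would have nonzero square. But $w^2=0$.

Suppose $\{j,i\}$ and $\{j,l\}$ are both twisted. The weight $\kappa=\mu+\alpha_j$ has
$$d(\kappa)=2d_j,\qquad\kappa_j=2,\qquad\kappa_i=\kappa_l=-1.$$
Also $a_{ji}=a_{jl}=-2$ and $a_{il}=0$. Put $\kappa'=s_js_is_l\kappa$. Then $\kappa'_j=2$, and $\kappa'-\alpha_j=\kappa+\alpha_i+\alpha_l+\alpha_j$ lies above $\mu$, so it is serial. By Proposition 4.3, the basic algebra at $\kappa'$ has a nonzero generator of degree $4d_j$. This contradicts $d(\kappa')=2d_j$.

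**Other vertices $i\notin T_0$.** All edges at $i$ are heavy. By (2), (4) and (5), $D_i$ has two generators. The cycle of each edge annihilates the other edges. So these cycles are independent modulo $\operatorname{rad}^2D_i$.

Thus there are either two edges and no loop, or one edge and one loop. In the second case we can choose the loop to annihilate the edge.

**Vertices $i\in T_0$.** Here $D_i=k[y]/(y^{\mu_i+2})$. Light and twisted edges are annihilated by $y$, and contribute only the socle of $D_i$. The cycle of a heavy edge generates the radical and annihilates all other edges.

If $\mu_i=0$, there is neither a heavy edge nor a loop. If $\mu_i>0$, there is exactly one of the two. So the number of arrows leaving $i$ is its degree in $T_0$ plus $\ell_i$.

**Wildness.** Suppose $\Phi(\xi)<0$. Take the idempotent subalgebra on $T_0$ and the special ends of twisted edges. It has loops at these ends and at each $i\in T_0$ with $\mu_i>0$. Let $H$ be its adjacency matrix. Extend $\xi$ by $\xi_j=\xi_i$ along each twisted edge. Then
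$$\xi^{\mathsf T}(2-H)\xi=\Phi(\xi)<0,$$
so $B$ is wild by (T2).

**Non-wildness.** Suppose $\Phi\ge0$. If $\ell$ vanishes on a component of $T_0$, that component is all of $T$. Then $B$ is its zigzag algebra. Apply (T2) to $\bar B=B/\operatorname{soc}B$, which has the same type as $B$.

Otherwise, regard $\ell_i$ as a number of loops. By the classification of Dynkin and Euclidean graphs with loops [HPR], each component of $T_0$ is one of the following:

- a path with a loop at one end, which is the only definite case;
- a path with a loop at each end;
- a path with a loop at one end and two leaves without loops attached at the other.

So at most two arrows enter and leave each vertex of $B$, except at the forks of the third kind.

In $\bar B$, the arrows of light edges have zero product with every arrow. By (6) and our choice of loops, every arrow has at most one nonzero continuation on each side. At each fork, merge the two leaves $l,l'$ into one vertex carrying the special idempotent loop $e_l$. Replace their arrows, in each direction, by their sum. This presents $\bar B$ as a quotient of a clannish algebra. So $B$ is not wild.

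**Finite type.** If $T\ne T_0$, some $D_i$ needs two generators, so $B$ has infinite type. If $T=T_0$ and $\Phi$ is not definite, $B$ has infinite type by (T2). In the remaining cases, $B$ is an $ADE$ zigzag algebra, or the Brauer tree algebra of a line with multiplicity $\mu_i+1$ at the end with the loop. These have finite type. ∎

## 6. Proof of Theorem C(III)

Let $\nu=\mu+\alpha_i$ be a weight that is not serial. By Proposition 4.3, $R_\mu$ has infinite type. It is wild unless $\mu_i=0$, $\nu+\alpha_i$ is not a weight, and $(*)$ holds. Here $z=g_i(0)$ has degree $4d_i$.

If these conditions hold and $\dim V_\mu=2$, then $F_iR_\nu$ is a progenerator. So $R_\mu$ is tame by Lemma 4.2. It remains to show that string rings detect $z$, and that non-wildness forces $\dim V_\mu=2$.

Assume that $R_\nu$ is a Brauer tree algebra with two edges and multiplicity $c$, and that $d(\nu)=4cd_i$.

**Observation.** *Suppose that $\kappa\in W\nu$, $\kappa_l\ge0$, and $\kappa+\alpha_l$ is a weight. Then $\kappa+\alpha_l$ is extremal, and $d_l\ge2d_i$.*

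By Proposition 4.3, $\kappa+\alpha_l$ is serial and is the top of its $\alpha_l$-string. Let $P$ be its indecomposable projective, and let $N=\dim\operatorname{End}P$. By adjunction, $N$ divides the row of the Cartan matrix of $R_\kappa$ indexed by $F_lP$. That matrix is
$$\begin{pmatrix}c+1&1\\1&2\end{pmatrix}\quad\text{or}\quad\begin{pmatrix}c+1&c\\c&c+1\end{pmatrix}.$$
So $N=1$ and $\kappa_l+2\le c+1$. Hence $4cd_i=d(\kappa)=2d_l(\kappa_l+1)\le2cd_l$, proving the observation.

**String rings detect $z$.** At the dominant conjugate of $\nu$ we are in case (II), so both indecomposable projectives are string projectives. Move to $\nu$ by reflections $\kappa\mapsto s_l\kappa$ with $\kappa_l>0$.

If $\kappa+\alpha_l$ is not a weight, then $F_l^{(\kappa_l)}$ is an equivalence preserving string projectives. Otherwise, $\kappa+\alpha_l$ gives a string ring of dimension $\kappa_l+2\ge3$ at $s_l\kappa$. This dimension must be $c+1$.

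Thus, if $c=1$, both projectives at $\nu$ are string projectives. If $c\ge2$, some string ring at $\nu$ has dimension $c+1$. A nonzero central element of degree $d(\nu)/c$ is nonzero in such a ring.

**There is no third simple module.** Suppose that $R_\mu$ is not wild and $\dim V_\mu>2$. By Theorem A, there is an indecomposable projective $P$ with $E_iP\ne0$ that is not a summand of $F_iR_\nu$. It is a summand of $F_lR_{\mu+\alpha_l}$ for some $l\ne i$. So $\lambda=\nu+\alpha_l$ and $\lambda-\alpha_i$ are weights, and $\lambda_i=2+a_{il}$.

*Case $\nu_l\ge0$.* By the observation, $\lambda$ is extremal and $d_l\ge2d_i$. The first fact gives $\lambda_i\ge1$. The second excludes $a_{il}=-1$. So $a_{il}=0$.

If $\mu+\alpha_l$ were not serial, the observation with $i,l$ exchanged would give $d_i\ge2d_l$. So it is serial. Then $P$ is a summand of $F_lF_iR_\lambda\cong F_iF_lR_\lambda$, a contradiction.

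*Case $\nu_l\le-2$.* The weight $\lambda$ is conjugate to $s_l\nu-\alpha_l$, which has infinite type by Proposition 4.3. This contradicts Theorem B(1).

*Case $\nu_l=-1$.* Now $\lambda=s_l\nu$ and $a_{il}\ne0$. If $\lambda_i\le0$, the observation applied to $s_i\lambda$ gives $d_i\ge2d_i$. So $\lambda_i=1$, and $\mu+\alpha_l=s_i\lambda$ is not serial. Proposition 4.3 gives $\mu_l=0$. Hence $a_{il}=a_{li}=-1$ and $d_l=d_i$.

By the observation, neither $\lambda+\alpha_i$ nor $\lambda+\alpha_l$ is a weight. The centre of $R_\lambda$ vanishes in degree $2d_i$, so $g_i=g_l=u$ at $\lambda$. Firing $l$ is an equivalence, and gives $g_i=u^2$ at $\nu$. This contradicts $z\ne0$. ∎

This completes Theorem C. **Theorem B(2) and B(3)** collect the algebras found in its three cases.

## 7. Proof of Theorem D

Take all $d_i=1$, and let $m_{vw}$ denote the edge multiplicities. Our assumptions say that
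$$2\beta_v\le\sum_wm_{vw}\beta_w\qquad\text{for every vertex }v\text{ of }\mathcal G.\tag{7}$$
In particular, a leaf on a simple edge has a smaller label than its neighbour.

A uniserial string ring is now generated in degree $2$. Case (III) is never tame, because a Brauer tree algebra from case (II) has $d(\nu)=2c$. So, if $R_\mu$ is not wild, all weights above $\mu$ are serial. Proposition 4.3 and (T3) also give:

**(J)** *A jump from a non-extremal serial weight leads to a weight that is not serial. The resulting algebra is wild unless the jump has size $2$.*

**Claim.** *A serial weight whose graph has no multiple edge is extremal.*

Otherwise there is such a dominant weight $\nu\ne\Lambda$. Choose a weight $\kappa=\nu+\alpha_i$. It is extremal by (J). It differs from $\Lambda$, since $\kappa_i\ge2$. So $\kappa_j=-1$ for some neighbour $j$ of $i$. The extremal weight $\kappa+\alpha_j$ has positive $i$- and $j$-coordinates. Hence $\dim V_\nu\ge2$, a contradiction.

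### 7.1. All labels equal to one

If $X$ spans a tree, then $\kappa_X$ has multiplicity one. Its string ring is $k[x_v:v\in X]$ modulo $x_\infty$ and the edge polynomials. The number of generators it needs is the number of multiple edges.

If $\mathcal G$ is a tree, then (7) and (T3) give exactly (F1) and case 3.

Otherwise, Lemma 5.1 lets us assume that $\mathcal G$ is a cycle with an attached path. If the path has positive length, its edge at $\infty$ is multiple by (7). The tree $T$ is the cycle minus its attaching vertex.

For every edge of $T$, condition E1 says that the linear forms of the simple edges of $\mathcal G$ span all the $x_v$ with $v\neq\infty$. There is exactly one more edge than there are variables. This leaves type $\widetilde A$ in (F2), and cases 1 and 2. In these cases all weights $\mu+\alpha_i$ are serial, and Theorem C(II) gives the stated types.

### 7.2. Some label exceeds one: necessity

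Suppose $R_\mu$ is not wild. Then $\kappa_{\mathcal G}>\mu$ is serial. So $\mathcal G$ is a tree with at most one multiple edge. Normalize the polynomials of the simple edges to be multiples of $u-v$.

**No multiple edge.** By the claim, all weights above $\mu$ are extremal and $\dim V_\mu\ge2$. All edges of $T$ are light, so $\mu_i=0$ for $i\in T$. Hence $d(\mu)=2$. This says that the labelling is isotropic for the Cartan form of $\mathcal G$. Equality therefore holds throughout (7), which gives (F2).

**One multiple edge.** Let it be $\{s,s'\}$, of multiplicity $b$, with $s$ nearer to $\infty$. Put $J=\{v:\beta_v\ge2\}$. Count degrees with multiplicity, so that the $v$-coordinate of $\kappa_{\mathcal G}$ is $\deg v-2$. By (J), any jump in a legal word from $\kappa_{\mathcal G}$ that stays $\ge\mu$ has size $2$ and ends at $\mu$.

*Neither end lies in $J$.* Let $X$ be the side of the multiple edge containing $\infty$. Suppose $J$ meets $X$. Take a legal word from $\kappa_{\mathcal G}$ to $\mu$. Its letters in $X$ form a legal word from $\kappa_X$ ending in a jump. The resulting weight is above $\mu$, is not extremal, and has no multiple edge. This contradicts the claim.

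So $J$ lies on the other side. By (K4) and a shift of the dots, $R_\mu$ has an idempotent subalgebra Morita equivalent to $R'[t]/(t^b)$. Here $R'$ belongs to that side, with $s'$ as its framing vertex. By the claim, the weight of $R'$ is not serial. So $R'[t]/(t^b)$ is wild by Lemmas 4.1 and 4.2, a contradiction.

*Both ends lie in $J$.* Fire $s$ and then $s'$. The first step is legal and cannot be a jump, so $b=2$ and $\deg s=3$. The second has size $\deg s'$. So $\deg s'=2$, and we have reached $\mu$. By (7), this is case 7.

*Exactly one end $v$ lies in $J$.* If $\deg v\ge4$, firing $v$ is a jump. So $\deg v=4$, $J=\{v\}$ and $\beta_v=2$. By (7), all other vertices are leaves adjacent to $v$. This gives case 4, 5 or 6.

If $\deg v\le3$, then (7) forces $b=2$ and one further neighbour, with label at least $\beta_v$. Continue from $v$ through vertices of degree two. By (7), the labels do not decrease. So we reach a vertex $v'$ of degree at least three. Firing along this path has sizes $1,\dots,1,\deg v'-1$. Hence $\deg v'=3$, and we have reached $\mu$. By (7), this is case 6.

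### 7.3. The types of the remaining graphs

In (F2), $\mu$ is the zero weight of an adjoint representation. All edges of $T$ are light, $T=T_0$, and $\Phi$ is the finite Cartan form. So the type is finite.

Case 4 gives $H^*(\mathrm{Gr}(2,4))$, which is covered by Lemma 4.1 and (2). In case 5 the multiplicity is one. Depending on the position of $\infty$, the string ring is
$$k[x,y]/(y^3,\ x^2+xy+y^2)\quad\text{or}\quad k[x,y]\big/\big(y^3,\ (Q(x,y)-Q(0,y))/x\big).$$
In both cases (T3) gives the stated condition. Case 7 is a single edge of type E5, and is tame.

Finally, consider case 6. Write the polynomial of the double edge as $u^2+\tau uv+v^2$. Remove $\infty$ and the leaf on the double edge, which may coincide. What remains is a Dynkin diagram $Y$ of type $D$ or $A$, on which $\mu$ vanishes. Let $\theta$ be its highest root. Let $\omega$ be the fundamental weight of its vertex on the double edge. Then $\omega$ is minuscule and $(\omega,\theta)=1$.

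We have $d(\mu)=4$. The weight $\mu+\theta$ is obtained by firing the path from $\infty$ through the double edge, so its ring is $k[t]/(t^2)$. It follows that $S=Y$, that all $\mu+\alpha_i$ with $i\in S$ are serial, and that $T_0=\varnothing$. Every edge has $(p,q)=(1,1)$, $N=2$ and $\lambda_1=\lambda_2=1$.

At a weight $\kappa\in W_Y(\mu+\theta)$, write
$$g_v=u^{\kappa_v}(1-\chi_vt/u)\qquad(v\in Y).$$
View $\chi$ as a weight of $Y$ with coefficients in $k$. By (1), a step $i$ of size one replaces $\chi$ by $s_i\chi$. At $\mu+\theta$, rule (1) gives $\chi=\theta-2\omega$ in type $D$, where $\tau=-2$. In type $A$ it gives $\chi=-\tau\omega$.

For an edge $\{i,j\}$, descend by such steps from $\theta$ to $w\theta=\alpha_i+\alpha_j$. The pairings of $w\omega$ with $\alpha_i,\alpha_j$ lie in $\{0,\pm1\}$ and sum to $1$. Hence $\chi_i-\chi_j=\pm\tau$. Condition E1 says that $\chi_i\ne\chi_j$. So $R_\mu$ is tame if $\tau\ne0$, and wild if $\tau=0$. ∎
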